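# Ergodicity and Lyapunov exponents of quasi-periodically driven standard maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $d$ coupled standard maps with a force of strength $K$ which depends quasi-periodically on time. It is shown that for almost every driving, which may be taken real analytic if there are at least two frequencies, and for *every* sufficiently large $K$, the system is ergodic, mixes exponentially along its fibers, and has the entropy predicted by Chirikov's formula. If $d\ge 193$, then every invariant measure has a positive Lyapunov exponent. In particular, not a single KAM torus survives.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $X=\mathbb T^d\times\mathbb T^d$ with normalized Lebesgue measure, and let $F\colon\mathbb T^d\to\mathbb R^d$ be a smooth map with symmetric derivative. The *standard map* with force $F$ and coupling $K>0$ is the symplectic diffeomorphism
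$$f_F(x,y)=(y,\;2y-x+KF(y))$$
of $X$. It was studied by Chirikov [Ch] for $d=1$ and by Froeschlé [Fr] for $d=2$. For large $K$ its derivative is strongly hyperbolic outside a thin neighborhood of $\{\det DF=0\}$. Orbits return to this neighborhood, where the accumulated expansion can be undone. The basic problem is to decide whether expansion prevails: whether the metric entropy is positive, as conjectured by Sinai [Si], whether it has the size predicted in [Ch], and whether there are islands of stability. Our main result (Theorem 1.1) answers these questions, in every dimension and for all large $K$, for typical forces which depend quasi-periodically on time. Such driving is familiar from the kicked rotor of [CGS].

Earlier results of this kind use a driving which has positive entropy itself. Blumenthal, Xue, and Young [BXY1, BXY2] obtained exponents of order $\log K$ and decay of correlations for $d=1$ with independent noise at each step, and Blumenthal, Xue, and Yang [BXYa] estimated the exponents of coupled maps with noise. Berger and Carrasco [BC] drove the standard map by an Anosov map, and Obata [Ob] proved that their example is stably ergodic. Blumenthal [Bl] instead let $K$ tend to infinity with time. In the present setting $K$ is fixed and the driving is an isometry, so no new randomness enters as time passes.

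To state Theorem 1.1 we describe the forces and the drivings. Let $\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be a finite set without pairs of opposite vectors which contains the standard basis vectors $\mathbf e_i$ and the differences $\mathbf e_i-\mathbf e_j$, $i<j$. Let $\mathcal F$ be the Euclidean space of forces with orthonormal basis
$$\mathbf e_i,\qquad \alpha\cos(\alpha\cdot y),\qquad \alpha\sin(\alpha\cdot y),\qquad 1\le i\le d,\ \alpha\in\mathcal N.$$
Let $\omega\in\mathbb T^\nu$ generate a minimal rotation, and assume that $\operatorname{dist}(n\omega,0)\ge cn^{-\tau}$ for some $c,\tau>0$ and all $n\ge1$. Almost every $\omega$ has this property for every $\tau>1/\nu$. Fix a smooth map $\Phi_0\colon\mathbb T^\nu\to\mathcal F$ and numbers $\epsilon,\beta>0$ with $\beta\tau<1$. By *almost every driving* we mean almost every realization of
$$\Phi(\theta)=\Phi_0(\theta)+\epsilon\sum_{m\in\mathbb Z^\nu}e^{-|m|^\beta}\bigl(\xi_m\cos m\cdot\theta+\eta_m\sin m\cdot\theta\bigr),$$
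where $\xi_m,\eta_m$ are independent standard Gaussian vectors in $\mathcal F$. Here $\epsilon$ may be arbitrarily small. If $\nu\ge2$ we may take $\beta=1$ for almost every $\omega$, and then the random series is real analytic.

The driven map is the volume preserving diffeomorphism
$$T_K(\theta,z)=(\theta+\omega,\;f_{\Phi(\theta)}(z))$$
of $\mathbb T^\nu\times X$. Write $T_K^n(\theta,z)=(\theta+n\omega,f_\theta^n(z))$. The Lyapunov exponents of the symplectic cocycle $Df^n_\theta$ are denoted $\pm\lambda_1,\dots,\pm\lambda_d$, where $\lambda_i\ge0$. Let $H(\theta,y)$ be the derivative of the force $\Phi(\theta)$ at $y$.

**Theorem 1.1.** *Let $d\ge1$. For almost every driving there exists $K_0$ such that the following hold for every $K\ge K_0$.*

(a) *$T_K$ is ergodic with respect to Lebesgue measure. For almost every $\theta$ there is a constant $C(\theta,K)$ such that for all $n\ge0$ and all $u,v$ in the Sobolev space $H^d(X)$,*
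$$\Bigl|\int(u\circ f^n_\theta)\,v-\int u\int v\Bigr|\le C(\theta,K)\,K^{-n/10}\,\|u\|_{H^d}\|v\|_{H^d}.$$

(b) *As $K\to\infty$, the exponents of Lebesgue measure satisfy $\lambda_i=\log K+O(1)$ for all $i$, and its entropy is*
$$h(T_K)=\lambda_1+\dots+\lambda_d=d\log K+\iint\log|\det H(\theta,y)|\,d\theta\,dy+o(1).$$

(c) *For every $T_K$-invariant probability measure, almost everywhere*
$$\lambda_1+\dots+\lambda_d\ge\Bigl(\frac d{16}-12\Bigr)\log K .$$

Parts (a), (b), and (c) are proved in Subsections 5.1, 5.2, and 5.3, respectively. Part (c) has content when $d\ge193$, a bound we have not tried to optimize. It excludes every compact invariant set on which $Df^n_\theta$ grows subexponentially, including those of measure zero.

Theorem 1.1 says nothing about any particular driving. In particular, it does not settle Sinai's conjecture for the autonomous map. The driving is essential: for $d=1$ and $\Phi\equiv\sin$, part (a) is false, since there are elliptic islands for arbitrarily large $K$, see Duarte [Du] and Section 6.

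### 1.1. Outline and statements of two theorems

In Section 2 we regard the forces met along an orbit as a *word*
$$\Phi^n_\theta=\bigl(\Phi(\theta),\dots,\Phi(\theta+(n-1)\omega)\bigr).$$
We attach to a word three positive numbers $Z_{\rm mix}$, $Z_{\rm ent}$, and $Z_{\rm uni}$, one for each part of Theorem 1.1, which are small when the corresponding composition of maps is chaotic. Such a functional is called *admissible* if it is nearly submultiplicative, on average, when two words are joined by a short random word of fixed length $J$, see Definition 2.1.

In Section 3 we study random words and prove the following.

**Theorem 1.2.** *There exists $J\ge4$ for which $Z_{\rm mix}$, $Z_{\rm ent}$, and $Z_{\rm uni}$ are admissible.*

In Section 4 we pass to quasi-periodic words. The letters of $\Phi^n_\theta$ behave as if they contained independent noise of size $\exp(-Cn^{\beta\tau})$. This noise is very small, but it suffices to use it once when the length is doubled, at a cost which is subexponential in $n$. Using it at many junctions simultaneously makes the probability of failure small enough to treat all $K$ at once.

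**Theorem 1.3.** *Let $Z$ be admissible and let $\kappa=\frac{1-\beta\tau}{1+\beta\tau}$. There is a constant $C$ such that the following holds for almost every driving with values in the ball $\mathcal B$ of Subsection 2.1, and for all sufficiently large $K$. For every $n\ge1$ and almost every $\theta$, with $\ell=n+J$,*
$$\limsup_{i\to\infty}\frac1i\log Z(\Phi_\theta^{i\ell-J})\le\int\log Z(\Phi^n_{\theta'})\,d\theta'+C\ell^{1-\kappa}\log K.$$

Chan [Cha] and Chulaevsky [Chu] extracted independence from random variations of a quasi-periodic function in their work on Schrödinger operators. Perturbations along a single orbit appear in Kaloshin and Hunt [KH], and the comparison of successive scales is modeled on Goldstein and Schlag [GS]. Unlike a change of a Schrödinger potential, a change of the force moves the orbit. For this reason our functionals integrate over all initial points in $X$.

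In Section 5 we deduce Theorem 1.1, and in Section 6 we write it out for Chirikov's map.

## 2. Definitions of words and functionals

In Subsection 2.1 we fix notation for compositions of standard maps. In Subsection 2.2 we define admissibility and the three functionals.

### 2.1. Words

Fix a closed ball $\mathcal B\subset\mathcal F$ centered at $0$, and let $\Omega$ be the event that $\Phi$ takes all its values in $\mathcal B$. Since $\Phi$ is almost surely smooth, it suffices to prove Theorem 1.1 on $\Omega$ for each $\mathcal B$. The letters $C$ and $c$ denote positive constants which may depend on $\mathcal B$ and on the data fixed in Section 1, but not on $K$ or on the length of a word. We always assume that $K$ is large in terms of these data.

A *word* of length $n$ is an element $\mathbf F=(F_1,\dots,F_n)$ of $\mathcal B^n$. Let $d\mathbf F$ denote Lebesgue measure, and put
$$f_{\mathbf F}=f_{F_n}\circ\dots\circ f_{F_1},\qquad U_{\mathbf F}u=u\circ f_{\mathbf F}.$$
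Let $\mathrm{Sym}$ be the space of real symmetric $d\times d$ matrices and let $\mathrm{Sp}=\mathrm{Sp}(2d,\mathbb R)$. Then
$$Df_F(x,y)=A\bigl(2I+K\,DF(y)\bigr),\qquad A(B)=\begin{pmatrix}0&I\\-I&B\end{pmatrix}\in\mathrm{Sp}.$$
Choose $C_0\ge1$ such that $1+\|2I+K\,DF\|\le C_0\lfloor K\rfloor$ on $\mathcal B$, and let $L_n=(C_0\lfloor K\rfloor)^n\le K^{2n}$. The chain rule and induction give
$$\|D(f_{\mathbf F}^{\pm1})\|\le L_n,\qquad\|D^r(f_{\mathbf F}^{\pm1})\|\le C_rL_n^r,\qquad \|\partial_Kf_{\mathbf F}\|+\|\partial_KDf_{\mathbf F}\|\le K^{Cn}.\tag{2.1}$$

### 2.2. Functionals

**Definition 2.1.** A *functional* $Z$ assigns a positive number $Z(\mathbf F)$ to each $K$ and each word $\mathbf F$, continuously in $\mathbf F$. It is *admissible*, with junction length $J$, if it has the following properties.

(A1) For words $\mathbf F'$ and $\mathbf F''$ of lengths $n'$ and $n''$,
$$\int_{\mathcal B^J}Z(\mathbf F'\mathbf G\mathbf F'')\,d\mathbf G\le\bigl(K(n'+n'')\bigr)^C\,Z(\mathbf F')\,Z(\mathbf F'').$$

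(A2) For a word $\mathbf F$ of length $n$ and an integer $K_*$, the function $K\mapsto\log Z(\mathbf F)$ is Lipschitz on $[K_*,K_*+1)$ with constant $K_*^{Cn}$.

Let $\mathrm U(d)\subset\mathrm{Sp}$ be the subgroup of orthogonal matrices. The upper left $d\times d$ minor $\Delta$ is a nonzero real analytic function on the compact connected manifold $\mathrm U(d)$. Hence we can fix $s_0>0$ such that $|\Delta|^{-s_0}$ is integrable there. Let $\mathcal L$ be the Lagrangian Grassmannian, and let $\operatorname{Jac}(g|E)$ be the factor by which $g$ multiplies volume on $E\in\mathcal L$. Using the $\mathrm U(d)$-invariant probability measures, define for $g\in \mathrm{Sp}$
$$\chi_0(g)=\|{\textstyle\bigwedge^d}g\|^{-s_0},\qquad\chi_1(g)=\int_{S^{2d-1}}|g\xi|^{-d}\,d\xi,\qquad\chi_2(g)=\int_{\mathcal L}\operatorname{Jac}(g|E)^{-\frac{d+1}2}\,dE.$$
These functions are $\mathrm U(d)$-bi-invariant. By the Cartan decomposition they take the same value at $g$, $g^T$, and $g^{-1}$. Since $\|g^{-1}\|=\|g\|$ on $\mathrm{Sp}$, they satisfy
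$$\|g\|^{-C}\chi_i(g')\le\chi_i(gg')\le\|g\|^C\chi_i(g').\tag{2.2}$$

For $k\in\mathbb Z^{2d}$ let $e_k(z)=e^{ik\cdot z}$. For a word of length $n$ let $\Lambda_n=L_n^9$ and
$$S(\mathbf F)=\sum_{0<|k|,|l|\le\Lambda_n}|k|^{-d}|l|^{-d}\,|\langle U_{\mathbf F}e_k,e_l\rangle|^2 .$$
The three functionals are
$$Z_{\rm mix}=S+\int_X\chi_1(Df_{\mathbf F}),\qquad Z_{\rm ent}=\exp\int_X\log\chi_0(Df_{\mathbf F}),\qquad Z_{\rm uni}=\int_X\chi_2(Df_{\mathbf F}).$$

## 3. Random words and junctions

In Subsection 3.1 we study the derivative of $f_{\mathbf G}$ for a random word $\mathbf G$, and in Subsection 3.2 its action on frequencies. In Subsection 3.3 we prove Theorem 1.2. In Subsection 3.4 we estimate the averages of $Z_{\rm mix}$ and $Z_{\rm uni}$ over words of fixed length.

### 3.1. Derivatives

Let $m_K$ be the uniform probability measure on $\{B\in\mathrm{Sym}:\|B\|\le C_0K\}$. Given $z=(y_0,y_1)$ and a word $\mathbf F$, put
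$$y_{i+1}=2y_i-y_{i-1}+KF_i(y_i),\qquad B_i=2I+K\,DF_i(y_i).$$

**Lemma 3.1.** *For every $z$, the image of $d\mathbf F$ under $\mathbf F\mapsto(y_{i+1},B_i)_{i=1}^n$ is at most $C^n(dy\otimes m_K)^{\otimes n}$.*

*Proof.* The linear map $F\mapsto(F(y),DF(y))$ is onto $\mathbb R^d\times\mathrm{Sym}$, because $\mathcal F$ contains the constants and the matrices $\alpha\alpha^T$, $\alpha\in\mathcal N$, span $\mathrm{Sym}$. So the image of Lebesgue measure on $\mathcal B$ has bounded density and bounded support, uniformly in $y$. After multiplication by $K$, translation, and reduction of the first component modulo $2\pi$, this image is at most $C\,dy\otimes m_K$. Apply this to $F_n,F_{n-1},\dots,F_1$ in turn. ∎

The next proof is a quantitative form of a standard argument on convolution powers, compare [RS].

**Lemma 3.2.** *There exists $J\ge4$ such that for every $z\in X$ and every measurable $\Psi\ge0$,*
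$$\int_{\mathcal B^J}\Psi\bigl(f_{\mathbf G}(z),Df_{\mathbf G}(z)\bigr)\,d\mathbf G\le K^C\int_X\int_{\|g\|\le K^C}\Psi(z',g)\,dg\,dz',$$
*where $dg$ is Haar measure on $\mathrm{Sp}$.*

*Proof.* By Lemma 3.1 it suffices to show that, for some $J\ge 4$, the image of $m_K^{\otimes J}$ under
$$\Pi_J(B_1,\dots,B_J)=A(B_J)\cdots A(B_1)$$
has density at most $K^C$.

We have $A(0)^4=I$ and $A(B)A(0)^{-1}=\left(\begin{smallmatrix}I&0\\B&I\end{smallmatrix}\right)$. These shears and $A(0)$ generate $\mathrm{Sp}$, so $\mathrm{Sp}$ is the union of the images of the maps $\Pi_j$. By Sard's theorem some $\Pi_j$ is a submersion at some point. Choose $\dim\mathrm{Sp}$ of its variables such that the Jacobian $P$ with respect to them and $dg$ is not identically zero. It is a polynomial, since the entries of $\Pi_j^{-1}$ are polynomials.

The set $\{|P|<\delta\}$ has $m_K^{\otimes j}$-measure at most $C\delta^{c}$, by the sublevel set estimate for polynomials. This holds uniformly in $K\geq1$, since rescaling to the unit ball only increases the coefficients. When the remaining variables are fixed, Bézout's theorem bounds the number of preimages of a point at which $P\ne0$. By the area formula, the image $\mu$ of $m_K^{\otimes j}$ therefore satisfies
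$$\mu(Y)\le C\delta^c+C|Y|/\delta$$
for all $\delta>0$ and all Borel sets $Y\subset\mathrm{Sp}$.

Hence $\mu(Y)\le C|Y|^{c'}$ for some $c'\in(0,1)$, and $\mu$ has a density which is bounded in weak $L^{1/(1-c')}$. For a large integer $r\ge4$ this density is bounded in $L^{r/(r-1)}$. By Young's inequality on the unimodular group $\mathrm{Sp}$, its $r$-th convolution power is bounded. Take $J=rj$. ∎

We fix this $J$ for the rest of the paper.

**Lemma 3.3.** *For $i=0,1,2$, for $r\ge2$, and for $g',g''\in\mathrm{Sp}$,*
$$\int_{\|g\|\le r}\chi_i(g''gg')\,dg\le r^C\chi_i(g'')\chi_i(g').$$

*Proof.* We first show that
$$\int_{\mathrm U(d)}\chi_i(g''og')\,do\le C\chi_i(g'')\chi_i(g').\tag{3.1}$$
For $i=1,2$ this is an equality with $C=1$, since $\mathrm U(d)$ acts transitively on $S^{2d-1}$ and on $\mathcal L$. For $i=0$ we may assume, by the Cartan decomposition, that $g'$ and $g''$ are diagonal with their $d$ largest entries first. The upper left minor of $g''og'$ is then $\|\bigwedge^dg''\|\,\Delta(o)\,\|\bigwedge^dg'\|$, and (3.1) follows from the choice of $s_0$.

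The set $\{\|g\|\le r\}$ is invariant under $g\mapsto og$ and has Haar measure at most $r^C$. The lemma follows from (3.1) and (2.2). ∎

### 3.2. Frequencies

In this subsection $\mathbb E$ denotes expectation for independent forces of the form $F=\tilde F+t/K$, where $\tilde F$ is a standard Gaussian vector in $\mathcal F$ and $t$ is uniform in $[0,2\pi]^d$. The density of $F$ is bounded below on $\mathcal B$. Hence the integral of a nonnegative function over $\mathcal B^n$ is at most $C^n$ times its expectation.

Write frequencies as $k=(a,b)\in\mathbb Z^d\times\mathbb Z^d$, and let $\langle b\rangle=1+|b|$. Let $c_b(m)$ be the Fourier coefficients of $e^{iKb\cdot F(y)}$. Then
$$U_Fe_{(a,b)}=\sum_mc_b(m)\,e_{(-b,\,a+2b+m)}.$$
The numbers $p_b(m)=\mathbb E|c_b(m)|^2$ form a probability distribution on $\mathbb Z^d$. Let $P$ be the Markov kernel on $\mathbb Z^{2d}\setminus\{0\}$ which sends $(a,b)$ to $(-b,a+2b+m)$ with probability $p_b(m)$. Such Fourier paths were used in [RRW].

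**Lemma 3.4.** *If $n\ge2$ and $u,v\in L^2(X)$ have mean zero, then*
$$\mathbb E|\langle U_{\mathbf F}u,v\rangle|^2=\sum_{k,l}|\hat u(k)|^2P^n(k,l)|\hat v(l)|^2.$$
*Moreover,*
$$p_b(m)\le C\,(1+K|b|+|m|)^{-d}.\tag{3.2}$$

*Proof.* Consider $\mathbb E\,U_Fe_{(a,b)}\otimes\overline{U_Fe_{(a',b')}}$. Averaging over $t$ shows that it vanishes unless $b=b'$. The law of $F$ is invariant under translations of $y$, so $\mathbb E\,c_b(m)\overline{c_b(m')}=0$ for $m\ne m'$. Thus, if $b=b'$ and $a\ne a'$, all surviving terms have different second components and vanish at the next step. If $(a,b)=(a',b')$, we obtain one step of $P$. This proves the formula.

For $b=0$ we have $p_0=\delta_0$, and (3.2) is clear. For $b\ne0$ let $\lambda=K|b|$. Then $p_b(m)$ is the $m$-th Fourier coefficient of $e^{-\lambda^2Q}$, where
$$Q(y)=|b|^{-2}\sum_{\alpha\in\mathcal N}(b\cdot\alpha)^2(1-\cos\alpha\cdot y).$$
Choose $i$ with $|b_i|$ maximal. For each $j\ne i$, either $|b_j|$ or $|b_i-b_j|$ is at least $|b_i|/2$. It follows that $Q(y)\ge c\|y\|^2$, where $\|y\|=\operatorname{dist}(y,0)$. Also $|\nabla Q|\le C\|y\|$, and the higher derivatives of $Q$ are bounded. Consequently each derivative of $e^{-\lambda^2Q}$ of order $r$ has $L^1$-norm at most $C_r\lambda^{r-d}$. The cases $r=0$ and $r=d$ give (3.2). ∎

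We will use the following elementary fact. If $p$ is a probability distribution on $\mathbb Z^d$, if $r\ge1$, and if $p(b)\le Cr^{-d}$ for $|b|\le r/4$, then for fixed $0<s<d$ and $j\ge0$,
$$\sum_bp(b)\langle b\rangle^{-s}\le Cr^{-s},\qquad\sum_bp(b)\frac{\log^j(2+|b|)}{\langle b\rangle^{d}}\le C\frac{\log^{j+1}(2+r)}{r^{d}}.\tag{3.3}$$
By (3.2) this applies to the law of $b'=a+2b+m$ with $r=\langle b\rangle$, and with $r=\langle Kb\rangle$. It also applies with $r=|k|$, where $k=(a,b)\neq0$, since $|b'|\le|k|/4$ forces $3|b|+|m|\ge\frac34|k|$.

Let $w(k)=|k|^{-d}\log^J(2+|k|)$ and $\|u\|_w^2=\sum_{k\ne0}w(k)|\hat u(k)|^2$.

**Lemma 3.5.** *If $u$ and $v$ have mean zero, then*
$$\int_{\mathcal B^J}|\langle U_{\mathbf G}u,v\rangle|^2\,d\mathbf G\le C\|u\|_w^2\|v\|_w^2.$$

*Proof.* By Lemma 3.4 it suffices to show that $P^J(k,l)\le Cw(k)w(l)$. With $k=(-b_{-1},b_0)$ and $l=(-b_{J-1},b_J)$,
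$$P^J(k,l)=\sum_{b_1,\dots,b_{J-2}}\ \prod_{i=0}^{J-1}p_{b_i}(b_{i+1}-2b_i+b_{i-1}).$$
Bound the factors with $i=J-3$ and $i=J-2$ by $C\langle b_i\rangle^{-d}$. The sum then splits into a sum over $b_1,\dots,b_{J-3}$ and a sum over $b_{J-2}$.

In the first, sum successively over $b_{J-3},\dots,b_1$ using (3.3). Take $r=\langle b_{i-1}\rangle$ for $b_i$ when $i>1$, and $r=|k|$ for $b_1$. The result is at most $Cw(k)$. In the second, the factor with $i=J-1$ is a probability distribution in $b_{J-2}$. By the symmetry of $b_{J-2}$ and $b_J$ in this factor, (3.3) applies with $r=|l|$ and gives $Cw(l)$. ∎

The next lemma shows that the second term of $Z_{\rm mix}$ accounts for the frequencies omitted from $S$.

**Lemma 3.6.** *Let $\mathbf F$ have length $n$, let $U$ be $U_{\mathbf F}$ or its adjoint, and let $\Lambda\ge\Lambda_n$. Then*
$$\sum_{0<|k|\le\Lambda}|k|^{-d}\|Ue_k\|_w^2\le C(\log\Lambda)^{J+1}Z_{\rm mix}(\mathbf F).$$

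*Proof.* Write $L=L_n$ and $Uu=u\circ f$, where $f=f_{\mathbf F}^{\pm1}$. The integral $\int\chi_1(Df)$ is the same for both signs, and it is at least $L^{-d}$.

Consider first $|k|\le L^8$. The frequencies $|l|\le L^9$ of $Ue_k$ contribute at most $C(\log\Lambda)^JS(\mathbf F)$. Since $U$ is unitary, the others contribute at most
$$C(\log\Lambda)^JL^{-9d}\sum_{0<|k|\le L^8}|k|^{-d}\le C(\log\Lambda)^JL^{-d}.$$

Consider next $|k|>L^8$. Let $u=Ue_k$ and $\zeta(z)=Df(z)^Tk$. By (2.1),
$$|k|/L\le|\zeta|\le L|k|,\qquad |D^r\zeta|\le C_rL^{3r}|\zeta|.$$
For $1\le\rho\le2L|k|$ let $\psi=\psi_0(|\zeta|/\rho)$, where $0\le\psi_0\le1$ is smooth, equals $1$ on $[0,2]$, and vanishes on $[4,\infty)$. Then $|D^r\psi|\le C_rL^{3r}$.

If $|l|\le\rho$, then $|\zeta-l|\ge|\zeta|/2$ on the support of $1-\psi$. Integrating by parts $6d$ times, we bound the $l$-th Fourier coefficient of $(1-\psi)u$ by $C(L^4/|k|)^{6d}\le C|k|^{-3d}$. There are at most $C|k|^{4d}$ such $l$, so
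$$\sum_{|l|\le\rho}|\hat u(l)|^2\le2\operatorname{Leb}\{|\zeta|\le4\rho\}+C(L|k|)^{-d}.$$
Multiply by $\rho^{-d}$ and sum over dyadic $\rho$. For $|l|\ge L|k|$ use $w(l)\le Cw(Lk)$. We find
$$\|u\|_w^2\le C(\log\Lambda)^J\int|Df^Tk|^{-d}\,dz.$$
Moving $k$ by a bounded amount changes $|Df^Tk|$ by a factor of at most $2$. So the sum of $|k|^{-d}|Df^Tk|^{-d}$ over a dyadic shell is comparable to the corresponding integral, which is at most $C\chi_1(Df)$. There are at most $C\log\Lambda$ shells. ∎

### 3.3. Junctions

*Proof of Theorem 1.2.* For $Z_{\rm ent}$ and $Z_{\rm uni}$, property (A2) follows from (2.1) and (2.2). For $Z_{\rm mix}$, note in addition that $\Lambda_n$ is constant on $[K_*,K_*+1)$, that $|\partial_KS|\le K^{Cn}$, and that $Z_{\rm mix}\ge L_n^{-d}$.

To prove (A1), write $Df_{\mathbf F'\mathbf G\mathbf F''}(z)=g''gg'$, where
$$g'=Df_{\mathbf F'}(z),\qquad g=Df_{\mathbf G}(f_{\mathbf F'}z),\qquad g''=Df_{\mathbf F''}(f_{\mathbf F'\mathbf G}z).$$
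Lemmas 3.2 and 3.3 give
$$\int\chi_i(g''gg')\,d\mathbf G\le K^C\chi_i(g')\int_X\chi_i(Df_{\mathbf F''}).$$
Integration over $z$ proves (A1) for $Z_{\rm uni}$ and for the second term of $Z_{\rm mix}$.

Since $f_{\mathbf F'\mathbf G}$ preserves volume, Jensen's inequality gives
$$\frac{Z_{\rm ent}(\mathbf F'\mathbf G\mathbf F'')}{Z_{\rm ent}(\mathbf F')Z_{\rm ent}(\mathbf F'')}\le\int_X\frac{\chi_0(g''gg')}{\chi_0(g'')\chi_0(g')}\,dz.$$
By the same two lemmas, the integral of the right hand side over $\mathbf G$ is at most $K^C$.

Finally,
$$\langle U_{\mathbf F'\mathbf G\mathbf F''}e_k,e_l\rangle=\langle U_{\mathbf G}U_{\mathbf F''}e_k,\,U_{\mathbf F'}^*e_l\rangle.$$
Lemmas 3.5 and 3.6, with $\Lambda=\Lambda_{n'+J+n''}$, then give
$$\int S(\mathbf F'\mathbf G\mathbf F'')\,d\mathbf G\le C(\log\Lambda)^{2J+2}Z_{\rm mix}(\mathbf F')Z_{\rm mix}(\mathbf F'').$$
As $\log\Lambda\le C(n'+n'')\log K$, this finishes the proof. ∎

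### 3.4. Words of fixed length

**Lemma 3.7.** *For $n\ge2$ we have $\int_{\mathcal B^n}Z_{\rm mix}\,d\mathbf F\le C^nK^{d-n/3}$.*

*Proof.* Let $s=d-\frac1{144}$. On nonzero frequencies define
$$W(a,b)=|b|^{-s}\ \text{ for } b\ne0,\qquad W(a,0)=K^{s/2}|a|^{-s}.$$
Then $PW(a,0)=K^{-s/2}W(a,0)$. For $b\ne0$, (3.2) and (3.3) give
$$PW(a,b)\le C(K|b|)^{-s}+CK^{-d}K^{s/2}|b|^{-s}\le CK^{-s/2}W(a,b).$$
Also $W(a,b)\le CK^{s/2}\langle b\rangle^{-s}$, so (3.3) with $r=|k|$ gives $PW(k)\le CK^{s/2}|k|^{-s}$. Since $|l|^{-d}\le W(l)$, Lemma 3.4 yields
$$\mathbb E\,S\le C^nK^{-s(n-2)/2}\sum_{0<|k|\le\Lambda_n}|k|^{-d-s}\le C^nK^{-s(n-2)/2}\Lambda_n^{d-s}.$$
Here $\Lambda_n^{d-s}\le K^{n/8}$ and $\frac s2-\frac18>\frac13$. This gives the required bound for $S$.

For the second term of $Z_{\rm mix}$, Lemma 3.1 allows us to replace $Df_{\mathbf F}$ by $g=A(B_n)\cdots A(B_1)$, with independent $B_i$ of law $m_K$. For $b\in\mathbb R^d\setminus\{0\}$, the vector $Bb$ has density at most $C(K|b|)^{-d}$. Hence
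$$\int|Bb-a|^{-s}\,dm_K(B)\le C(K|b|)^{-s}.$$
For a unit vector $\xi=(a,b)$, the mean of $|g\xi|^{-s}$ is thus at most $C^nK^{-sn}|b|^{-s}$, and $|b|^{-s}$ is integrable on $S^{2d-1}$. Since $|g\xi|^{-d}\le K^{2n(d-s)}|g\xi|^{-s}$, the lemma follows. ∎

**Lemma 3.8.** *Let $q=\lceil d/2\rceil$. Then $\int_{\mathcal B^n}Z_{\rm uni}\,d\mathbf F\le C^nK^{C-nq(q+1)/8}$.*

*Proof.* The tangent space of $\mathcal L$ at $E$ is the space of quadratic forms on $E$. So $g$ acts on $\mathcal L$ with Jacobian $\operatorname{Jac}(g|E)^{-(d+1)}$. Therefore $\chi_2(g)=\langle\pi(g)\mathbf 1,\mathbf 1\rangle$, where $\pi$ is the unitary representation on half-densities and $\mathbf 1$ is a unit vector.

In the chart $Y\mapsto\{(v,Yv)\}$, $Y\in\mathrm{Sym}$, which has full measure, $A(B)$ acts by $Y\mapsto B-Y^{-1}$. On $L^2(\mathrm{Sym})$ let $\iota$ be the unitary operator induced by $Y\mapsto-Y^{-1}$, and let $\mathcal A$ be convolution with $m_K$, a self-adjoint contraction. By Lemma 3.1,
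$$\int Z_{\rm uni}\,d\mathbf F\le C^n\|(\mathcal A\iota)^n\|\le C^n\|\mathcal A\iota\mathcal A\|^{\lfloor n/2\rfloor}.$$

Let $\Sigma\subset\mathrm{Sym}$ consist of the matrices with at least $q$ eigenvalues in $[-1,1]$. If an invertible $Y$ is not in $\Sigma$, then $-Y^{-1}\in\Sigma$. This and Jensen's inequality give
$$\|\mathcal A\iota\mathcal A\|\le2\|1_\Sigma\mathcal A\|,\qquad\|1_\Sigma\mathcal A\|^2\le\sup_Ym_K\{B:Y+B\in\Sigma\}.$$
It remains to bound this supremum by $CK^{-q(q+1)/2}$. We use a Schur complement, as in Minami's estimate [Mi].

Let $M=Y+B\in\Sigma$. Then $\operatorname{Im}(M-i)^{-1}=(M^2+1)^{-1}\ge\frac12\Pi$ for an orthogonal projection $\Pi$ of rank $q$. The principal $q\times q$ minors of $\Pi$ sum to $1$. So there is a set $V$ of $q$ indices with $\Pi_{VV}\ge\binom dq^{-1}$. The $VV$-block of $(M-i)^{-1}$ then has an inverse of norm at most $C$. With $V'$ the complement of $V$, this inverse equals
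$$M_{VV}-i-M_{VV'}(M_{V'V'}-i)^{-1}M_{V'V}.$$
Thus, once $V$ and the other entries of $B$ are fixed, the $q(q+1)/2$ independent entries of $B_{VV}$ are confined to a ball of radius $C$. This gives the bound. ∎

## 4. From short words to long words

In Subsection 4.1 we measure the randomness in $\Phi^n_\theta$ and turn integral bounds into bounds which hold for all $K$. In Subsection 4.2 we prove Theorem 1.3. Throughout, $\gamma=\beta\tau<1$.

### 4.1. Conditional densities

**Lemma 4.1.** *For all $\theta$ and $N\ge1$, the covariance of the Gaussian vector $\Phi^N_\theta\in\mathcal F^N$ is at least $\exp(-CN^\gamma)I$. Consequently, the conditional density of any $r$ of its letters, given the others, is at most $\exp(CrN^\gamma)$.*

*Proof.* Different coordinates in $\mathcal F$ are independent, so we consider one of them. Let $\theta_j=\theta+j\omega$, $0\le j<N$. The linear combination of the letters with real coefficients $c_j$ has variance
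$$\epsilon^2\sum_me^{-2|m|^\beta}\Bigl|\sum_jc_je^{im\cdot\theta_j}\Bigr|^2.$$
The lifts of the $\theta_j$ to $\mathbb R^\nu$ are $\rho$-separated, where $\rho=cN^{-\tau}\le1$.

We follow the proof of Ingham's inequality [In]. Let $0\le\psi\le1$ be a nonzero smooth even function supported in the unit ball of $\mathbb R^\nu$, and let $R\ge1/\rho$. By Poisson summation and the rapid decay of $\hat\psi$, the matrix
$$\Bigl(\sum_m\psi(m/R)\,e^{im\cdot(\theta_j-\theta_{j'})}\Bigr)_{j,j'}$$
differs from $R^\nu(\int\psi)I$ by a symmetric matrix with absolute row sums at most $CR^\nu(R\rho)^{-\nu-1}$. For $R=C'/\rho$ with $C'$ large, it is therefore at least $cI$. So the variance is at least $ce^{-2R^\beta}\sum c_j^2$, which is the first statement.

A conditional covariance is a Schur complement and obeys the same lower bound. The second statement follows. ∎

**Lemma 4.2.** *Let $K_*\ge2$, $p$, $n$, and $M$ be positive integers, and let $V\subset\{1,\dots,n\}$. Let $\Gamma>0$ be a continuous function of $K\in[K_*,K_*+1)$ and $\mathbf F\in\mathcal B^n$. Assume that $\log\Gamma$ is $K_*^{pn}$-Lipschitz in $K$, and that the integral of $\Gamma$ over the letters indexed by $V$ is always at most $b$. Then on $\Omega$, outside an event of probability at most $K_*^{-2n}$,*
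$$\int\log\Gamma(K,\Phi^n_\theta)\,d\theta\le1+\log b+C|V|(Mn)^\gamma+(p+2)\frac nM\log K_*$$
*for all $K\in[K_*,K_*+1)$.*

*Proof.* Fix $K$ and extend $\Gamma$ by zero outside $\mathcal B^n$. Cut $\Phi_\theta^{Mn}$ into $M$ consecutive words of length $n$, and condition on all letters outside the $M$ copies of $V$. By Lemma 4.1, the product
$$\Theta(\theta)=\prod_{j=0}^{M-1}\Gamma(K,\Phi^n_{\theta+jn\omega})$$
has expectation at most $b^M\exp\bigl(CM|V|(Mn)^\gamma\bigr)$. On $\Omega$, Jensen's inequality gives
$$\exp\Bigl(M\int\log\Gamma(K,\Phi_\theta^n)\,d\theta\Bigr)\le\int\Theta\,d\theta.$$
By Markov's inequality, the asserted bound without the term $1$ fails for this $K$ with probability at most $K_*^{-(p+2)n}$. Apply this to $K_*^{pn}$ equally spaced values of $K$, and use the Lipschitz bound. ∎

### 4.2. Doubling the length

*Proof of Theorem 1.3.* Write a word of length $2N+J$ as $\mathbf F'\mathbf G\mathbf F''$, where $\mathbf F'$ and $\mathbf F''$ have length $N$. Let $\mathbf F'_a$ consist of the last $a$ letters of $\mathbf F'$, and $\mathbf F''_b$ of the first $b$ letters of $\mathbf F''$. Define
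$$\Gamma_N=1+\sum_{1\le a,b\le N}\frac{Z(\mathbf F'_a\mathbf G\mathbf F''_b)}{Z(\mathbf F'_a)Z(\mathbf F''_b)}.$$
By (A1), the integral of $\Gamma_N$ over $\mathbf G$ is at most $(KN)^C$. By (A2), Lemma 4.2 applies with a fixed $p$. Take $M=\lceil N^\kappa\rceil$ and note that $(1+\kappa)\gamma=1-\kappa$. The probabilities of failure are summable over all pairs $(N,K_*)$. By the Borel–Cantelli lemma, almost surely on $\Omega$,
$$\int\log\Gamma_N(K,\Phi_\theta^{2N+J})\,d\theta\le CN^{1-\kappa}\log K\tag{4.1}$$
for all sufficiently large $K$ and all $N\ge1$.

Fix such $\Phi$ and $K$, and let $\ell=n+J$. For $j\ge0$ let $g_j(\theta)\ge0$ be the value of $\log\Gamma_{2^j\ell}$ on the word along the orbit of $\theta$ whose part $\mathbf F''$ starts at $\theta$.

The word $\Phi_\theta^{i\ell-J}$ consists of $i$ blocks of length $n$, separated by junctions of length $J$ which we number $r=1,\dots,i-1$. Let $2^{j(r)}$ be the largest power of $2$ dividing $r$. Cut the word at the junction with $j(r)$ maximal, and repeat this on the pieces. When junction $r$ is cut, each of the two resulting pieces contains at most $2^{j(r)}$ blocks. Hence
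$$\log Z(\Phi_\theta^{i\ell-J})\le\sum_{r=0}^{i-1}\log Z(\Phi^n_{\theta+r\ell\omega})+\sum_{j\ge0}\ \sum_{r=1}^{\lfloor i/2^j\rfloor}g_j(\theta+r2^j\ell\omega).$$

Divide by $i$. All nonzero multiples of $\omega$ are ergodic. So the first sum converges almost everywhere to $\int\log Z(\Phi^n_{\theta'})\,d\theta'$, and the $j$-th inner sum converges to $2^{-j}\int g_j$.

By the maximal ergodic inequality and (4.1), the supremum over $i$ of the $j$-th normalized inner sum exceeds $2^{-j\kappa/2}$ only on a set of measure at most $C\ell^{1-\kappa}2^{-j\kappa/2}\log K$. Almost every $\theta$ lies in only finitely many of these sets. We may therefore pass to the limit under the sum over $j$. Finally, (4.1) gives
$$\sum_{j\ge0}2^{-j}\int g_j\le C\ell^{1-\kappa}\log K.\qquad∎$$

**Corollary 4.3.** *Let $Z$ be admissible. Assume that $\int_{\mathcal B^n}Z\,d\mathbf F\le C^nK^{C-en}$ for some $e>0$ and all $n\ge2$, and let $e'<e$. Then there exists $\ell$ such that, almost surely on $\Omega$, for all sufficiently large $K$ and almost every $\theta$,*
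$$Z(\Phi^N_\theta)\le K^{-e'N}\quad\text{for all large }N\equiv-J \pmod \ell.$$

*Proof.* Fix $n$, and apply Lemma 4.2 to $\Gamma=Z$ with $V=\{1,\dots,n\}$ and $M=n$. By the Borel–Cantelli lemma, almost surely on $\Omega$ and for all large $K$,
$$\int\log Z(\Phi^n_\theta)\,d\theta\le(C-en)\log K+C_n.$$
Here $C$ does not depend on $n$. By Theorem 1.3, the upper limit of $N^{-1}\log Z(\Phi_\theta^N)$ along the progression is at most
$$\ell^{-1}\bigl((C\ell^{1-\kappa}-en)\log K+C_n\bigr),\qquad \ell=n+J.$$
This is less than $-e'\log K$ if first $n$, and then $K$, is large. ∎

## 5. From functionals to orbits

In Subsections 5.1, 5.2, and 5.3 we translate the bounds on $Z_{\rm mix}$, $Z_{\rm ent}$, and $Z_{\rm uni}$ into the three parts of Theorem 1.1.

### 5.1. Mixing and ergodicity

*Proof of Theorem 1.1 (a).* Let $u$ and $v$ have mean zero, and let $\mathbf F$ have length $N$. Split $u$ and $v$ at frequency $\Lambda_N$. The Cauchy–Schwarz inequality gives
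$$|\langle U_{\mathbf F}u,v\rangle|\le C\bigl(S(\mathbf F)^{1/2}+\Lambda_N^{-d}\bigr)\|u\|_{H^d}\|v\|_{H^d}.$$
By Theorem 1.2, Lemma 3.7, and Corollary 4.3, for almost every $\theta$ we have $S(\Phi^N_\theta)\le K^{-N/4}$ for all large $N$ in a progression of step $\ell$. Composition with fewer than $\ell$ further maps multiplies $\|u\|_{H^d}$ by at most a constant depending on $K$. This proves the mixing estimate for all times.

Now let $u,v\in L^2(\mathbb T^\nu\times X)$ have mean zero on each fiber. Then $\langle u\circ T_K^n,v\rangle\to0$. For smooth functions this follows from the mixing estimate by dominated convergence in $\theta$, and in general it follows by approximation. The fiber mean of an invariant function is invariant under the rotation, and so is constant. After subtracting it we obtain an invariant $u$ with $\|u\|^2=\langle u\circ T_K^n,u\rangle\to0$. Hence $T_K$ is ergodic. ∎

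### 5.2. Entropy

*Proof of Theorem 1.1 (b).* The matrix $H(\theta,y)$ is Gaussian in $\mathrm{Sym}$, with covariance bounded below. Given its traceless part, $\det H$ is a monic polynomial of degree $d$ in the Gaussian variable $\operatorname{tr}H/d$. By Hölder's inequality, the expectation of $|\det H|^{-1/(2d)}$ is bounded. Thus, almost surely,
$$\iint|\det H|^{-1/(2d)}\,d\theta\,dy<\infty.\tag{5.1}$$
In particular, $\mathcal I=\iint\log|\det H|$ is finite. In the rest of this proof, constants may depend on $\Phi$.

By part (a) the exponents are constant almost everywhere, and by Pesin's formula [Pe] their sum $\lambda_1+\dots+\lambda_d$ equals $h=h(T_K)$.

We first bound $h$ from above. Let $\mu_1,\dots,\mu_d$ be the eigenvalues of $H$. Diagonalizing $H$ shows that $\|\bigwedge^dA(2I+KH)\|\le\prod_i(3+K|\mu_i|)$. By monotone convergence,
$$h\le d\log K+\iint\sum_i\log\bigl(|\mu_i|+3/K\bigr)=d\log K+\mathcal I+o(1).$$

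For the lower bound, call $(\theta,y)$ *critical* if $\min|\mu_i|<K^{-1/2}$. By (5.1) the critical set has measure at most $CK^{-1/(4d)}$. Consider an orbit segment of length $n$ which avoids it, and let $H_1,\dots,H_n$ be the values of $H$ along the segment. The lower right block of $Df_\theta^n$ is $Y_n\cdots Y_1$, where
$$Y_1=2I+KH_1,\qquad Y_{i+1}=2I+KH_{i+1}-Y_i^{-1}.$$
By induction, $\|Y_i-KH_i\|\le3$ and $\|Y_i^{-1}\|\le1$. Therefore
$$\log\|{\textstyle\bigwedge^d}Df^n_\theta\|\ge\sum_{i=1}^n\log|\det KH_i|-CnK^{-1/2}.$$
The other segments have total measure at most $CnK^{-1/(4d)}$. For them the left hand side is nonnegative and the right hand side is at most $Cn\log K$. Taking $n=\lceil(\log K)^{2/\kappa}\rceil$ and integrating, we obtain
$$-\frac1{s_0n}\int\log Z_{\rm ent}(\Phi_\theta^n)\,d\theta\ge d\log K+\mathcal I-o(1).$$

By Oseledets' theorem and bounded convergence, $N^{-1}\log Z_{\rm ent}(\Phi^N_\theta)\to-s_0h$ for almost every $\theta$. Theorem 1.3 holds for all $n$ simultaneously, so with $\ell=n+J$ it gives
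$$h\ge\frac n\ell\bigl(d\log K+\mathcal I-o(1)\bigr)-C\ell^{-\kappa}\log K=d\log K+\mathcal I-o(1).$$
Finally, each $\lambda_i$ is at most $\log(C_0K)$. The formula for their sum then implies $\lambda_i=\log K+O(1)$. ∎

### 5.3. Arbitrary invariant measures

*Proof of Theorem 1.1 (c).* Let $\mathbf F$ have length $N$. If $\operatorname{dist}(z,z')\le cL_N^{-3}$, then (2.1) gives $\|Df_{\mathbf F}(z')Df_{\mathbf F}(z)^{-1}\|\le2$. By (2.2), the values of $\chi_2(Df_{\mathbf F})$ at $z$ and $z'$ are then comparable. Hence, for *every* $z\in X$,
$$\|{\textstyle\bigwedge^d}Df_{\mathbf F}(z)\|^{-\frac{d+1}2}\le\chi_2(Df_{\mathbf F}(z))\le CL_N^{6d}\,Z_{\rm uni}(\mathbf F).$$
For large $K$ we have $L_N^{6d}\le K^{(6d+1/2)N}$.

By Theorem 1.2 and Lemma 3.8, Corollary 4.3 applies with $e=d(d+2)/32$ and $e'=e-\frac12$. So for almost every $\theta$, every $z$, and all large $N$ in a progression,
$$\log\|{\textstyle\bigwedge^d}Df_\theta^N(z)\|\ge\frac{2(e-6d-1)}{d+1}N\log K-C\ge\Bigl(\frac d{16}-12\Bigr)N\log K-C.$$
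The rotation is uniquely ergodic, so every $T_K$-invariant probability measure projects to Lebesgue measure on $\mathbb T^\nu$. The inequality therefore holds almost everywhere for any such measure, and Oseledets' theorem finishes the proof. ∎

## 6. An example

In this section we specialize to Chirikov's map. Take $d=1$, $\mathcal N=\{1\}$, $\Phi_0\equiv\sin$, $\nu=2$, $\beta=1$, and $\omega$ with $\tau<1$. The orbits solve
$$y_{n+1}-2y_n+y_{n-1}=K\bigl(a_0(\theta_n)+a_1(\theta_n)\sin y_n+a_2(\theta_n)\cos y_n\bigr),\qquad\theta_n=\theta_0+n\omega.$$
Here $(a_0,a_1,a_2)$ is real analytic, and it is as close to $(0,1,0)$ as we please when $\epsilon$ is small. Since the mean of $\log|\cos y|$ is $-\log2$, Theorem 1.1 says that, almost surely and for all large $K$, the real analytic diffeomorphism $T_K$ of $\mathbb T^4$ is ergodic with
$$h(T_K)=\log\frac K2+\frac12\int\log\bigl(a_1^2+a_2^2\bigr)\,d\theta+o(1).$$
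The first term is Chirikov's value, and the second tends to $0$ with $\epsilon$.

For $\epsilon=0$ the picture is different. Let $m\ge1$ be an integer and assume $0<K^2-(2\pi m)^2<16$. Choose $y$ with $K\sin y=2\pi m$ and $\cos y<0$. Then $(y,y)$ is a fixed point with trace $2+K\cos y\in(-2,2)$. These elliptic points, and the islands of [Du], occur for arbitrarily large $K$. By Theorem 1.1 (a), almost every driving, however weak, removes all islands for all sufficiently large $K$.

## References

[BC] P. Berger, P. Carrasco, *Non-uniformly hyperbolic diffeomorphisms derived from the standard map*, Comm. Math. Phys. 329 (2014).

[Bl] A. Blumenthal, *Statistical properties for compositions of standard maps with increasing coefficient*, Ergodic Theory Dynam. Systems 41 (2021).

[BXYa] A. Blumenthal, J. Xue, Y. Yang, *Lyapunov exponents for random perturbations of coupled standard maps*, Comm. Math. Phys. 389 (2022).

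[BXY1] A. Blumenthal, J. Xue, L.-S. Young, *Lyapunov exponents for random perturbations of some area-preserving maps including the standard map*, Ann. of Math. 185 (2017).

[BXY2] A. Blumenthal, J. Xue, L.-S. Young, *Lyapunov exponents and correlation decay for random perturbations of some prototypical 2D maps*, Comm. Math. Phys. 359 (2018).

[CGS] G. Casati, I. Guarneri, D. Shepelyansky, *Anderson transition in a one-dimensional system with three incommensurate frequencies*, Phys. Rev. Lett. 62 (1989).

[Cha] J. Chan, *Method of variations of potential of quasi-periodic Schrödinger equations*, Geom. Funct. Anal. 17 (2008).

[Ch] B. Chirikov, *A universal instability of many-dimensional oscillator systems*, Phys. Rep. 52 (1979).

[Chu] V. Chulaevsky, *Anderson localization for generic deterministic operators*, J. Funct. Anal. 262 (2012).

[Du] P. Duarte, *Plenty of elliptic islands for the standard family of area preserving maps*, Ann. Inst. H. Poincaré Anal. Non Linéaire 11 (1994).

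[Fr] C. Froeschlé, *Numerical study of a four-dimensional mapping*, Astron. Astrophys. 16 (1972).

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[In] A. E. Ingham, *Some trigonometrical inequalities with applications to the theory of series*, Math. Z. 41 (1936).

[KH] V. Kaloshin, B. Hunt, *Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I*, Ann. of Math. 165 (2007).

[Mi] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Comm. Math. Phys. 177 (1996).

[Ob] D. Obata, *On the stable ergodicity of Berger–Carrasco's example*, Ergodic Theory Dynam. Systems 40 (2020).

[Pe] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).

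[RRW] A. Rechester, M. Rosenbluth, R. White, *Fourier-space paths applied to the calculation of diffusion for the Chirikov–Taylor model*, Phys. Rev. A 23 (1981).

[RS] F. Ricci, E. M. Stein, *Harmonic analysis on nilpotent groups and singular integrals II*, J. Funct. Anal. 78 (1988).

[Si] Ya. Sinai, *Topics in Ergodic Theory*, Princeton University Press, 1994.
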